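\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\e}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\title{\Large\bf Density of Ancient Solutions\\ of the Periodic Navier-Stokes Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the incompressible Navier-Stokes equations on the torus $\T^d$:
$$
u_t-\Delta u+u\cdot\nabla u+\nabla p=f,\ \ \dv u=0 .
$$
Bardos and Tartar conjectured for $d=2$ that the states reached by the flow at a given time are dense in $L^2$. Constantin, Foias, Kukavica and Majda obtained density for the norm of $H^{-1}$, by a method that is confined to two dimensions. We prove density in every dimension. If $d\ge3$ and $f=0$, each smooth divergence free field of zero mean is a limit in $C^\infty$ of values of smooth solutions which exist for all negative times. These solutions emerge from Kolmogorov flows, and they are built from a series whose terms have additive decay rates as $t\to-\infty$. If $d=2$ and $f\in L^2$ is independent of time, the values of the solutions which exist for all real times are dense in the energy space.
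\end{abstract}

\section{Introduction}

Our subject is the incompressible Navier-Stokes equations (NS) on $\T^d=(\R/2\pi\Z)^d$, $d\ge2$:
\begin{equation}\label{NS}
u_t-\Delta u+u\cdot\nabla u+\nabla p=f,\ \ \dv u=0,\ \ u(0,x)=u_0(x).
\end{equation}
Here $u$ is the velocity, $p$ is the pressure, and $f$ is a divergence free force independent of time. Both $u$ and $f$ are real and have zero mean. With the Leray projector $\PP$, a {\it mild solution} is a solution of
\begin{equation}\label{NSI}
u(t)=e^{t\Delta}u_0+\int_0^te^{\tau\Delta}f\,d\tau-\mathscr B(u,u),\qquad
\mathscr B(u,v)=\int_0^te^{(t-\tau)\Delta}\PP\dv(u\otimes v)\,d\tau .
\end{equation}
For $f=0$, the scaling $u\mapsto Nu(N^2t,Nx)$ turns solutions of period $2\pi N$ into solutions on $\T^d$. We write $NS(u_0)$ for the solution and $T(u_0)$ for its life span. A solution is {\it ancient} if it is defined on $(-\infty,0]$, and {\it eternal} if it is defined on $\R$.

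Under the unforced Stokes equation every trigonometric polynomial can be followed for all negative times, so the values of ancient solutions are dense. In their work on backward uniqueness, Bardos and Tartar \cite{BT} conjectured that density survives for NS in two dimensions: the states reached at a given positive time should be dense in the energy space. Constantin, Foias, Kukavica and Majda \cite{CFKM} proved in the periodic case that the values of eternal solutions are dense for the norm of $H^{-1}$. Their argument rests on the planar identities
\begin{equation}\label{orth}
\int(u\cdot\nabla u)\cdot u\,dx=0,\qquad \int(u\cdot\nabla u)\cdot\Delta u\,dx=0 .
\end{equation}
Other dissipative equations behave differently. For the Kuramoto-Sivashinsky equation only the solutions on the attractor exist for all negative times \cite{KM}; see \cite{GT} for further examples. Barnes, Liew and Titi \cite{BLT} have recently returned to the conjecture. Among their results, trigonometric polynomials typically cannot be continued backward under NS, so the argument for the Stokes equation has no direct analogue.

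For $d\ge3$ the second identity in \eqref{orth} fails, and we know of no density result in any topology. The familiar ancient solutions, such as shear flows, Beltrami flows and flows independent of one coordinate, are all very special.

Our starting point is an idea of Li, Ozawa and Wang \cite{LOW}. They took data with spectrum in a half space $\{\xi_1\ge\rho\}$ and used the fact that frequencies add under the nonlinearity. The $n$-th correction of the iteration then lives in $\{\xi_1\ge n\rho\}$, where the Duhamel operator gains a factor $1/(n\rho)$. Once the first $n_0$ iterates are under control, this gain beats their size at all later steps. Such data are never real. We keep the mechanism and change the one-sided quantity: we use the rate at which a perturbation of a Kolmogorov flow decays as $t\to-\infty$. These rates also add, and their positivity is compatible with real solutions.

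We use the following notation. $A\lesssim B$ means $A\le CB$, where the constant may change from line to line, and $A\sim B$ means that $A\lesssim B\lesssim A$. The standard basis of $\R^d$ is $e_1,\dots,e_d$. The symbol of $\PP$ at the frequency $k$ is $\PP_k$, and $L^p$ norms are taken with respect to the normalized measure. The main result is

\begin{thm}\label{th1}
Let $d\ge3$ and $f=0$. Let $\phi\in C^\infty(\T^d)$ be divergence free with zero mean. Then there are smooth solutions $u^{(n)}$ of NS on $(-\infty,0]\times\T^d$ such that
$$
u^{(n)}(0)\to\phi\quad\text{in }C^\infty(\T^d).
$$
Each of them emerges from a Kolmogorov flow: for $u=u^{(n)}$ there are $N\in\mathbb N$, a vector $A\perp e_d$ and $C,c>0$ with
\begin{equation}\label{kolm}
\big\|u(t)-e^{-N^2t}\sin(Nx_d)A\big\|_2\le C\exp\big(-c\,e^{-N^2t}\big),\qquad t\le0 .
\end{equation}
\end{thm}

In two dimensions we can allow any force. Let $H$ be the space of divergence free fields in $L^2(\T^2)$ with zero mean.

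\begin{thm}\label{th2}
Let $d=2$ and $f\in H$. Then the values $u(0)$ of the eternal solutions of NS are dense in $H$. In particular, $\{NS(u_0)(t):u_0\in H\}$ is dense in $H$ for every $t>0$.
\end{thm}

\begin{rem}\rm We add some comments on the two theorems.
\begin{itemize}
\item[\rm(i)] By a translation in time, Theorem \ref{th1} shows that for every $T>0$ the states reached at time $T$ by smooth solutions are dense in $C^\infty$. No smallness or regularity hypothesis is made on $NS(\phi)$. If $d=3$ and $T(\phi)=\infty$, then $u^{(n)}$ is eternal for large $n$, because $NS(\phi)$ is small in $H^1$ at some time.

\item[\rm(ii)] Several ingredients of the proof of Theorem \ref{th1} are borrowed. The continued fraction in Lemma \ref{eig} is that of Meshalkin and Sinai \cite{MS}. Expansions to high order around an unstable shear flow go back to Grenier \cite{Gr}. The large component of our perturbation comes from the lift-up effect \cite{EP}. The creation of low frequencies by a decaying wave packet, used in Section \ref{sec4}, is the mechanism of Bourgain and Pavlovi\'c \cite{BP} and of Coiculescu and Palasek \cite{CP}. The induction in that section resembles the saturation argument of Agrachev and Sarychev \cite{AS}.

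\item[\rm(iii)] Theorem \ref{th2} is the periodic Bardos-Tartar conjecture. Its proof is independent of Theorem \ref{th1}: we show that the solutions of \cite{CFKM} converge in a critical norm. Only excerpts of \cite{BLT} were available to us, so we claim no priority over that preprint for the planar statement. Nothing from it is used here.

\item[\rm(iv)] We do not treat no-slip boundary conditions, or a nonzero force when $d\ge3$.
\end{itemize}
\end{rem}

\subsection{Function spaces}

For a periodic field with Fourier coefficients $\widehat u(k)$, put
$$
\|u\|_{X^0}=\sum_k|\widehat u(k)|,\qquad \|u\|_{X^{-1}}=\sum_{k\ne0}\frac{|\widehat u(k)|}{|k|}.
$$
The space $X^0$ is an algebra contained in $L^\infty$. The norm of $X^{-1}$, used for NS by Lei and Lin \cite{LL}, is invariant under the scaling. Convergence of the data in $X^{-1}$ implies convergence of the solutions in much stronger norms at positive times (Proposition \ref{stab}). So it will be enough to approximate in $X^{-1}$.

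The plan is as follows. Section \ref{sec2} studies the equation linearized at a Kolmogorov flow. In Section \ref{sec3} we construct ancient solutions and compute the large scale flow that they leave behind. Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{sec4} and \ref{sec5}. The stability result in $X^{-1}$ is proved in the Appendix.

\section{Linearized equation at a Kolmogorov flow}\label{sec2}

In Sections \ref{sec2}--\ref{sec4} we assume $d\ge3$ and $f=0$. In this section and the next one, time is denoted by $s$, we write $z=x_d$, and frequencies lie in $N^{-1}\Z^d$ with $N\in5\mathbb N$. For a large parameter $R$, put
\begin{equation}\label{U}
a=e^{-s},\qquad U=a\sin z\,(e_1+Re_2).
\end{equation}
This is a solution of NS. For a symmetric tensor $F$, consider
\begin{equation}\label{lin}
\partial_sv-\Delta v+\PP\dv(U\otimes v+v\otimes U+F)=0,\qquad\dv v=0 .
\end{equation}
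Multiplication by $U$ shifts frequencies by $\pm e_d$. Hence \eqref{lin} decouples into the {\it lines} $\kk=k+\Z e_d$, and $k_2$ is constant on each line. For a complex field with spectrum on one line, $\|v\|$ is the $\ell^2$ norm of its coefficients. Constants are independent of $R$ and $N$ unless we write $C_R$.

\subsection{The unstable eigenvalue}

Define
$$
g_m=1-\frac1{m^2+9/25},\qquad(\mathcal L\omega)_m=\frac3{10}\big(g_{m+1}\omega_{m+1}-g_{m-1}\omega_{m-1}\big),\qquad m\in\Z .
$$
Thus $g_0=-16/9$, $g_1=9/34$, $g_2=84/109$, and $9/34\le g_m<1$ for $m\ne0$.

\begin{lem}\label{eig}{\rm(Inviscid instability)}
There are $\mu_0>1/4$ and a nonzero, real, exponentially decaying sequence $\chi$ with $\chi_{-m}=(-1)^m\chi_m$ and $\mathcal L\chi=\mu_0\chi$.
\end{lem}
\pf For $\lambda>0$ and $m\ge1$, define $\rho_m>0$ by the continued fraction $\rho_m=(\lambda/g_m+\rho_{m+1})^{-1}$. Its partial quotients are at least $\lambda$, so it converges and is continuous in $\lambda$. We have $\rho_m<g_m/\lambda$ and $\rho_m\rho_{m+1}\le(1+\lambda^2)^{-1}$.

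Put $y_0=1$, and $y_m=-\rho_my_{m-1}$, $y_{-m}=(-1)^my_m$ for $m\ge1$. Then $y$ decays exponentially, and $\lambda y_m/g_m=y_{m+1}-y_{m-1}$ for $m\neq0$. The same equation holds at $m=0$ if and only if $2\rho_1=9\lambda/16$.

At $\lambda=5/6$ we have $\rho_2<1$, so
$$
2\rho_1>\frac2{85/27+1}=\frac{27}{56}>\frac{15}{32}=\frac{9\lambda}{16}.
$$
The opposite inequality holds for large $\lambda$. Hence there is a root $\lambda>5/6$. Take $\chi_m=y_m/g_m$ and $\mu_0=3\lambda/10$. \epf

We fix numbers $\mu,\mu'$ and $K\ge1$ with
\begin{equation}\label{mu}
1/4<\mu<\mu'<\mu_0,\qquad(1+K^{-2})^{1/2}<4\mu .
\end{equation}

\subsection{Energy inequalities}

Let $D$ be the diagonal matrix with $D_{22}=(KR)^{-2}$ and all other diagonal entries equal to $1$. For vectors and tensors put
$$
\|v\|_*=\|D^{1/2}v\|,\qquad\|F\|_*=\|D^{1/2}FD^{1/2}\| .
$$
Then $\|v\|_*\le\|v\|\le KR\|v\|_*$. We write $\|\nabla v\|_*=\||\nabla|v\|_*$.

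\begin{lem}\label{energy}{\rm(Growth on a line)}
A solution of \eqref{lin} on any line satisfies
\begin{equation}\label{en1}
\tfrac12\partial_s\|v\|^2+\|\nabla v\|^2\le Ra\|v\|^2+\|F\|\|\nabla v\| .
\end{equation}
If $R$ is large and $|k_2|\le R^{-4}$ on the line, then
\begin{equation}\label{en2}
\tfrac12\partial_s\|v\|_*^2+\|\nabla v\|_*^2\le2\mu a\|v\|_*^2+C\|F\|_*\big(\|\nabla v\|_*+\|v\|_*\big).
\end{equation}
\end{lem}
\pf We have $\dv(U\otimes v+v\otimes U)=U\cdot\nabla v+v_d\partial_zU$. Pairing \eqref{lin} with $v$ gives \eqref{en1}.

For \eqref{en2}, pair with $Dv$ and first ignore $\PP$. The transport term has zero real part, and
$$
|\langle v_d\partial_zU,Dv\rangle|\le a\|v_d\|\Big(\|v_1\|+\frac1K\,\frac{\|v_2\|}{KR}\Big)\le\frac a2(1+K^{-2})^{1/2}\|v\|_*^2 .
$$
Since $|D^{-1/2}k|\le|k|+1$, we also have $|\langle\dv F,Dv\rangle|\le\|F\|_*(\|\nabla v\|_*+\|v\|_*)$.

It remains to bound the effect of $\PP$. Let $G=U\otimes v+v\otimes U+F$. From $k\cdot\widehat v=0$ we get $|k\cdot D\widehat v|\le|k_2||\widehat v_2|$. Therefore
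$$
|\langle\dv G,(I-\PP)Dv\rangle|\le|k_2|\,\|G\|\,\|v_2\|\lesssim R^{-4}\big(R^2a\|v\|_*+R^2\|F\|_*\big)R\|v\|_* .
$$
By \eqref{mu}, this is admissible for large $R$. \epf

\subsection{Solutions that vanish in the past}

\begin{lem}\label{seed}{\rm(Unstable solution)}
Let $R$ be large, $\e\in\R^d$ and $|\e|\le R^{-4}$. On the line $\frac35e_1+\e+\Z e_d$, equation \eqref{lin} with $F=0$ has a solution $V_\e$, defined for all $s\in\R$, with the following properties.
\begin{itemize}
\item[\rm(i)] $\|V_\e(s)\|_*\lesssim e^{-\mu'a}\min(1,e^{-s/4})$.
\item[\rm(ii)] For fixed $R,m,s$, the coefficient of $V_\e(s)$ at $k^m=\frac35e_1+\e+me_d$ is continuous at $\e=0$.
\item[\rm(iii)] The second and the last component of $V_0+\overline{V_0}$ are $R\theta$ and $w$, where $\theta$ and $w$ are functions of $(s,x_1,z)$ that do not depend on $R$. The function $\theta$ is not identically zero, has zero average in $z$, and satisfies
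\begin{equation}\label{theta}
\partial_s\theta+a\sin z\,\partial_1\theta+aw\cos z=\Delta\theta .
\end{equation}
\end{itemize}
\end{lem}
\pf Let $\kappa$ be the part of $k^m$ orthogonal to $e_d$, and let $\beta=\kappa\cdot(e_1+Re_2)=\frac35+O(R|\e|)$. We look for $V_\e$ in the divergence free form
$$
V_\e=We_d+\frac{i\kappa}{|\kappa|^2}\partial_zW+\Theta\Big(e_1+Re_2-\frac{\beta\kappa}{|\kappa|^2}\Big).
$$
After the pressure is eliminated, \eqref{lin} becomes the Orr-Sommerfeld and Squire system
\begin{equation}\label{OS}
\partial_s\Delta W+i\beta a\sin z\,(\Delta+1)W=\Delta^2W,\qquad
\partial_s\Theta+i\beta a\sin z\,\Theta+aW\cos z=\Delta\Theta .
\end{equation}
For $\omega_m=|k^m|^2\widehat W(k^m)$, the first equation reads
\begin{equation}\label{chain}
\partial_s\omega_m=-|k^m|^2\omega_m+a\big((\mathcal L+\mathcal E)\omega\big)_m,\qquad\|\mathcal E\|_{\ell^2\to\ell^2}\lesssim R|\e| ,
\end{equation}
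with $\mathcal E$ tridiagonal.

{\it Step 1. An invariant cone.} The operator $\mathcal L$ is skew for the form $Q(\omega,\omega')=\sum g_m\omega_m\overline{\omega'_m}$. This form is bounded and invertible, and it has exactly one negative square. Put $\chi^+=\chi$ and $\chi^-_m=(-1)^m\chi_m$, so that $\mathcal L\chi^\pm=\pm\mu_0\chi^\pm$. Skewness gives $Q(\chi^\pm,\chi^\pm)=0$, and then
$$
Q(\chi^+,\chi^-)=-2\sum_{m\text{ odd}}g_m\chi_m^2<0 .
$$
The plane spanned by $\chi^\pm$ thus contains a negative direction, and $Q$ is uniformly positive on its $Q$-orthogonal complement. Write $\omega=\alpha_+\chi^++\alpha_-\chi^-+\zeta$ with $\zeta$ in that complement. Set $\nu^2=|\alpha_-|^2+Q(\zeta,\zeta)$. Then $\|\omega\|^2\sim|\alpha_+|^2+\nu^2$.

Let $\sigma=1+aR|\e|$. Since $\chi$ decays exponentially and $g_m>0$ for $m\ne0$, \eqref{chain} gives
$$
|\partial_s\alpha_\pm\mp\mu_0a\alpha_\pm|\lesssim\sigma\|\omega\|,\qquad\partial_sQ(\omega,\omega)\le C\sigma\|\omega\|^2 .
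$$
We have $Q(\zeta,\zeta)=Q(\omega,\omega)-2Q(\chi^+,\chi^-)\,{\rm Re}(\alpha_+\overline{\alpha_-})$. It follows that
\begin{equation}\label{nu}
\partial_s\nu^2\le C\sigma\|\omega\|^2 .
\end{equation}
Choose $s_0$ very negative and independent of $R$. For large $R$, the ratio $\sigma/a$ is then as small as we wish on $(-\infty,s_0]$. On this interval the cone $\{\nu\le|\alpha_+|\}$ is forward invariant, and inside it $\partial_s|\alpha_+|\ge\mu'a|\alpha_+|$.

{\it Step 2. Existence.} Solve \eqref{chain} with a multiple of $\chi^+$ as datum at time $-l$, normalized so that $\alpha_+(s_0)=1$. By Step 1, $\|\omega(s)\|\lesssim e^{-\mu'a}$ on $[-l,s_0]$. As $l\to\infty$, a subsequence converges coordinatewise to a solution with
\begin{equation}\label{normal}
\alpha_+(s_0)=1,\qquad\|\omega(s)\|\lesssim e^{-\mu'a}\quad(s\le s_0).
\end{equation}
Solve the second equation of \eqref{OS} from $s=-\infty$. Its homogeneous part is a contraction, so $\|\Theta(s)\|\le\int_{-\infty}^sa\|W\|\lesssim e^{-\mu'a}$. This proves (i) for $s\le s_0$. For $s\ge s_0$ it follows from \eqref{en2} and $|k^m|\ge1/2$.

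{\it Step 3. The case $\e=0$.} We claim that \eqref{normal} determines $\omega$. The difference of two such solutions has $\alpha_+(s_0)=0$, so by Step 1 it satisfies $|\alpha_+|\le\nu$ for $s\le s_0$. Then \eqref{nu} gives $\partial_s\nu^2\le C\nu^2$. Since $\nu$ decays faster than any exponential as $s\to-\infty$, it vanishes. This proves the claim, and (ii) follows by coordinatewise compactness.

For $\e=0$, the system \eqref{OS} does not involve $R$, and the second component of $V_0$ is $R\Theta$. Equation \eqref{chain} and the datum $\chi^+$ are invariant under $\omega_m\mapsto(-1)^m\omega_{-m}$. So $W$ is even under $z\mapsto\pi-z$. Then $\Theta$ is odd and has zero average in $z$. Finally, $\Theta\not\equiv0$ because $W\not\equiv0$. \epf

\section{Ancient solutions near a Kolmogorov flow}\label{sec3}

Fix a real trigonometric polynomial $b$ on $\T^d$ with spectrum in $\{|j|\le L\}$, $L\ge1$. From now on constants may depend on $b$. We take $R$ large and $N\ge LR^9$.

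\subsection{Superposition of decay rates}

Put
$$
E(s)=\exp\big(-\mu e^{-s}+s/10\big),\qquad s_1=2\log R .
$$
Then $E'=(\mu a+\frac1{10})E$ and $E(s_1)\le R^{1/5}$. Let $\Pi_\kk$ be the restriction of the spectrum to the line $\kk$. For $n\ge1$, define
$$
[v]_n=\sum_\kk\Big(\sup_{s\le s_1}\frac{\|\Pi_\kk v\|^2}{E^{2n}}+\int_{-\infty}^{s_1}\frac{\|\nabla\Pi_\kk v\|^2+n\|\Pi_\kk v\|^2}{E^{2n}}\,ds\Big)^{1/2}.
$$
Define $[v]_{n,*}$ in the same way with $\|\cdot\|_*$. On each line $\sum_k(|k|^2+n)^{-1}\lesssim n^{-1/2}$, so
\begin{equation}\label{gain}
\sum_\kk\|E^{-n}\Pi_\kk v\|_{L^2((-\infty,s_1);X^0)}\lesssim n^{-1/4}[v]_n .
\end{equation}

We seek a solution $u=U+\sum_{n\ge1}u_n$. The first term is the real field
$$
u_1=\frac1R\sum_j\widehat b(j)V_{j/N}+\text{complex conjugate}.
$$
For $n\ge2$, $u_n$ is the solution of \eqref{lin} with
$$
F=F_n:=\sum_{l=1}^{n-1}u_l\otimes u_{n-l}
$$
that starts from zero at $s=-\infty$. By induction, $u_n$ is real, has zero mean, and lives on finitely many lines, all with $|k_2|\le nL/N$.

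Two quantities add along this series. The frequency $k_2$ remains very small for $n\le R^5$, and there we use \eqref{en2}. The decay rate $n\mu a$ exceeds the growth rate $Ra$ for $n>R^5$, and there the crude bound \eqref{en1} is enough.

\begin{lem}\label{series}{\rm(Convergence of the series)}
There are $\delta,C_0>0$ such that, with $q=C_0/R$, all $u_n$ are well defined and
\begin{align}
[u_n]_{n,*}&\le\delta q^nn^{-2},&&n\le R^5,\label{star}\\
[u_n]_n&\le KR\,\delta q^nn^{-2},&&n\ge1 .\label{all}
\end{align}
\end{lem}
\pf By Lemma \ref{seed}(i) and $\mu<\mu'$, the function $\|V_\e\|_*/E$ is bounded and is square integrable against $(1+a)\,ds$. Together with \eqref{en2}, this gives $[V_\e]_{1,*}\lesssim1$. Hence $[u_1]_{1,*}\le C_1/R$.

Let $n\ge2$. If $n\le R^5$, then $|k_2|\le R^{-4}$ and $2\mu\le n\mu$; we use \eqref{en2} and read all the norms below with a star. If $n>R^5$, then $R\le n\mu$, and we use \eqref{en1}. In both cases $v=E^{-n}\Pi_\kk u_n$ satisfies
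$$
\tfrac12\partial_s\|v\|^2+\|\nabla v\|^2+\tfrac n{10}\|v\|^2\le C\|E^{-n}\Pi_\kk F_n\|\big(\|\nabla v\|+\|v\|\big).
$$
By this inequality, the solutions with zero datum at a time $s'$ converge as $s'\to-\infty$. Their limit obeys
$$
[u_n]_n\lesssim\sum_\kk\|E^{-n}\Pi_\kk F_n\|_{L^2_s\ell^2}.
$$
In $u_l\otimes u_{n-l}$ we estimate the factor with the larger index by \eqref{gain}, and the other factor in $L^\infty_s\ell^2$. Young's inequality gives
\begin{equation}\label{rec}
[u_n]_n\le C_2n^{-1/4}\sum_{l=1}^{n-1}[u_l]_l\,[u_{n-l}]_{n-l}.
\end{equation}

Note that $\sum_ll^{-2}(n-l)^{-2}\le16n^{-2}$. With $\delta=1/(16C_2)$ and $C_0=C_1/\delta$, the starred form of \eqref{rec} proves \eqref{star} by induction. This implies \eqref{all} for $n\le R^5$. For $n>R^5$, \eqref{rec} and the induction hypothesis give
$$
[u_n]_n\le KRn^{-1/4}\cdot KR\,\delta q^nn^{-2},
$$
and $KRn^{-1/4}\le KR^{-1/4}\le1$. \epf

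Since $qE(s_1)\lesssim R^{-4/5}$, the series $\sum u_n$ converges in $L^2((-\infty,s_1);X^0)$. So $u$ is a mild solution on bounded subintervals of $(-\infty,s_1]$. By Proposition \ref{stab} it is smooth on $(-\infty,s_1]$. Moreover $\|u(s)-U(s)\|_2\lesssim E(s)$. Therefore
\begin{equation}\label{resc}
u^{R,N}(t,x)=Nu(N^2t+s_1,Nx)
\end{equation}
is a smooth ancient solution on $\T^d$ that satisfies \eqref{kolm}.

\subsection{The large scale flow}

Let $\langle\cdot\rangle$ denote the spatial average, and put
$$
\Gamma=\int_\R\big\langle|\nabla\theta|^2-\theta^2\big\rangle\,ds .
$$
The frequencies of $\theta$ are $\pm\frac35e_1+me_d$ with $m\ne0$. They all have length greater than one, so $\Gamma>0$.

\begin{prop}\label{output}
We have
$$
\lim_{R\to\infty}\limsup_{N\to\infty}\big\|u^{R,N}(0)-\Gamma\,\PP\dv(b^2e_2\otimes e_2)\big\|_{X^{-1}}=0 .
$$
\end{prop}
\pf The norm is scale invariant, so we estimate the terms of the series at time $s_1$. For $n\ge2$, let $G_n=U\otimes u_n+u_n\otimes U+F_n$. Then
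\begin{equation}\label{duh}
\widehat{u_n}(k,s)=-\int_{-\infty}^se^{-|k|^2(s-s')}\,\PP_k\big(i\widehat{G_n}(k,s')k\big)\,ds' .
\end{equation}

{\it Step 1. Negligible terms.} Clearly $\|U(s_1)\|_{X^{-1}}\lesssim R^{-1}$. On the part of a line where $|k|\ge1/2$, the $X^{-1}$ norm is controlled by the $\ell^2$ norm. So Lemma \ref{seed}(i) gives $\|u_1(s_1)\|_{X^{-1}}\lesssim R^{-1/2}$. In the same way, the frequencies $|k|\ge1/2$ of $u_2(s_1)$ contribute at most $C[u_2]_2E(s_1)^2\lesssim R^{-3/5}$.

For $n\ge3$ we use \eqref{duh}, \eqref{gain}, \eqref{all} and $aE\in L^2(\R)$:
$$
\|u_n(s_1)\|_{X^{-1}}\le\int_{-\infty}^{s_1}\|G_n\|_{X^0}\,ds\lesssim R^2\big(qR^{1/5}\big)^n .
$$
The sum over $n\ge3$ is $O(R^{-2/5})$.

What remains are the coefficients of $u_2$ at $k=j/N$, $0<|j|\le2L$. After the scaling they become
\begin{equation}\label{low}
N\widehat{u_2}(j/N,s_1)=-\int_{-\infty}^{s_1}e^{-|j|^2(s_1-s)/N^2}\,\PP_j\big(i\widehat{G_2}(j/N,s)j\big)\,ds .
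\end{equation}
By \eqref{star}, every entry of $G_2$ other than the $(2,2)$ entry contributes $O(R^{-1}E(s_1)^2)=O(R^{-3/5})$. The $(2,2)$ entry is
\begin{equation}\label{22}
(u_1\cdot e_2)^2+2Ra\sin z\,(u_2\cdot e_2).
\end{equation}
We now fix $R$ and let $N\to\infty$.

{\it Step 2. The first term of \eqref{22}.} By Lemma \ref{seed}(ii) and the bound on $[V_\e]_{1,*}$, the coefficient sequence of $V_{j/N}$ converges to that of $V_0$ in $L^2((-\infty,s_1);\ell^2)$. Hence the coefficient of $(u_1\cdot e_2)^2$ at $j/N$ converges in $L^1(-\infty,s_1)$ to $\widehat{b^2}(j)\langle\theta^2\rangle$.

{\it Step 3. The second term of \eqref{22}.} We need the coefficients of $u_2\cdot e_2$ at $k=j/N\pm e_d$. On the line $j/N+\Z e_d$, the terms $U\cdot\nabla u_2$ and $(u_2\cdot e_d)\partial_zU$ are bounded by $C_RN^{-1}aE^2$. For the first one this holds because $k_1,k_2=O(1/N)$. For the second one we use $\dv u_2=0$ at the frequencies $j/N+me_d$ with $m\ne0$, and \eqref{duh} at the frequency $j/N$.

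So only $F_2=u_1\otimes u_1$ survives in \eqref{duh}. We have $k\to\pm e_d$ and $\PP_ke_2\to e_2$. As in Step 2, it follows that
$$
R\,\widehat{u_2}(k,s)\cdot e_2\to\mp i\,\widehat{b^2}(j)\int_{-\infty}^se^{-(s-s')}\big\langle w\theta e^{\mp iz}\big\rangle(s')\,ds' .
$$
The left side is bounded by $C_RE(s)^2$. Therefore the coefficient of the second term of \eqref{22} at $j/N$ converges in $L^1(-\infty,s_1)$ to $2aY\,\widehat{b^2}(j)$, where
$$
Y(s)=\int_{-\infty}^se^{-(s-s')}\langle w\theta\cos z\rangle(s')\,ds' .
$$

{\it Step 4. The constant.} By Fubini's theorem and the energy identity for \eqref{theta},
$$
\int_\R2aY\,ds=\int_\R a\langle w\theta\cos z\rangle\,ds=-\int_\R\langle|\nabla\theta|^2\rangle\,ds .
$$
Hence $\int_{-\infty}^{s_1}(\langle\theta^2\rangle+2aY)\,ds\to-\Gamma$ as $R\to\infty$. So, as $N\to\infty$ and then $R\to\infty$, \eqref{low} approaches $\Gamma\,\PP_j(ij_2e_2)\,\widehat{b^2}(j)$. This is the coefficient of $\Gamma\,\PP\dv(b^2e_2\otimes e_2)$. \epf

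\section{Proof of Theorem \ref{th1}}\label{sec4}

Let $\mathcal G$ be the set of values $u(0)$ of the smooth ancient solutions that satisfy \eqref{kolm} for some $N,A,C,c$. It is invariant under the forward flow, as long as the solution exists. Let $\mathcal A$ be the set of smooth fields that are limits in $X^{-1}$ of elements of $\mathcal G$. By Proposition \ref{stab},
\begin{equation}\label{flow}
\phi\in\mathcal A,\ \ 0<t<T(\phi)\ \Longrightarrow\ NS(\phi)(t)\text{ is a limit in }C^\infty\text{ of elements of }\mathcal G .
\end{equation}
Letting $t\to0$, we see that $\mathcal A$ is the closure of $\mathcal G$ in $C^\infty$. So we must show that $\mathcal A$ contains every smooth divergence free field of zero mean.

Let $\mathcal V$ be the linear space of the fields $\PP(\partial_2\rho\,e_2)$, where $\rho$ is a real trigonometric polynomial. After adding a constant to $\rho$, we can approximate $(\rho/\Gamma)^{1/2}$ in $C^\infty$ by trigonometric polynomials $b$. Proposition \ref{output} then gives
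\begin{equation}\label{V}
\mathcal V\subset\mathcal A .
\end{equation}

\begin{lem}\label{packet}{\rm(Effect of a wave packet)}
Let $\phi$ be smooth with $\phi+\mathcal V\subset\mathcal A$. Let $\xi\in\Z^d$ with $\xi_2\ne0$, let $\eta=\PP_\xi e_2$, and let $b$ be a real trigonometric polynomial. Then
$$
\phi-\PP\dv(b^2\eta\otimes\eta)+\mathcal V\subset\mathcal A .
$$
\end{lem}
\pf We may replace $\phi$ by any element of $\phi+\mathcal V$. So it suffices to prove that $\phi^*:=\phi-\PP\dv(b^2\eta\otimes\eta)$ belongs to $\mathcal A$. For large $N$, put
$$
h_0=2N|\xi|\,\PP\big(b(x)\cos(N\xi\cdot x)e_2\big),\qquad h=e^{t\Delta}h_0 .
$$
All the frequencies of $h_0$ have $k_2\neq0$. Hence $h_0\in\mathcal V$ and $\phi+h_0\in\mathcal A$. These frequencies are $\pm N\xi+O(1)$, so in $X^0$
\begin{equation}\label{h}
h=2N|\xi|e^{-N^2|\xi|^2t}\,b(x)\cos(N\xi\cdot x)\,\eta+O(e^{-N^2t/2}).
\end{equation}
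If $k$ and $k'$ are two of them, then $|\widehat h(k)\cdot k'|\lesssim|\widehat h(k)|$, because $\widehat h(k)\cdot k=0$. Thus $\|h\cdot\nabla h\|_{X^0}\lesssim N^2e^{-N^2t}$.

Write $NS(\phi+h_0)=h+r$. By \eqref{NSI},
$$
\|r(t)\|_{X^0}\le C+C\int_0^t(t-\tau)^{-1/2}\Big(Ne^{-N^2\tau/2}\|r\|_{X^0}+\|r\|_{X^0}^2\Big)d\tau .
$$
In the variable $N^2t$, the linear term has the kernel $(t-\tau)^{-1/2}e^{-\tau/2}$, which is independent of $N$. Its integral over $\tau\ge\tau_0$ is uniformly small if $\tau_0$ is large, and on $[0,\tau_0]$ the singular Gronwall inequality applies. For $t\le1/N$ the quadratic term is at most $CN^{-1/2}\sup\|r\|_{X^0}^2$. A continuity argument now shows that the solution is smooth on $[0,1/N]$, with $\|r\|_{X^0}\lesssim1$.

The terms $h\otimes r$, $r\otimes h$ and $r\otimes r$ have norm $O(1/N)$ in $L^1(0,1/N;X^0)$. For fixed $k$, \eqref{h} gives
$$
\int_0^{1/N}\widehat{h\otimes h}(k)\,dt\to\widehat{b^2}(k)\,\eta\otimes\eta,\qquad\int_0^{1/N}\|h\otimes h\|_{X^0}\,dt\lesssim1 .
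$$
So \eqref{NSI} yields $\widehat r(k,1/N)\to\widehat{\phi^*}(k)$. Since $r(1/N)$ is bounded in $X^0$, it converges to $\phi^*$ in $X^{-1}$. Also $h(1/N)\to0$ in $X^0$. By \eqref{flow}, $(h+r)(1/N)\in\mathcal A$. Hence $\phi^*\in\mathcal A$. \epf

\noindent{\bf Proof of Theorem \ref{th1}.} Let $n$ be a unit vector with $0<n_2<1$, and let $\xi=e_2-n_2n$. Then $\xi_2\ne0$ and $\PP_\xi e_2=n_2n$. Approximating $\xi$ by rational vectors, we see that the directions of the vectors $\eta$ in Lemma \ref{packet} are dense in a hemisphere. So there are $\eta_1,\dots,\eta_J$ among them such that the matrices $\eta_i\otimes\eta_i$ form a basis of the symmetric matrices.

Let $\phi$ be smooth and divergence free with zero mean. Then $\phi=\PP\dv S$ for the symmetric tensor $S=\Delta^{-1}(\nabla\phi+\nabla\phi^T)$. Write $S=-\sum\rho_i\,\eta_i\otimes\eta_i$. Adding constants to the $\rho_i$ does not change $\dv S$, so we may assume $\rho_i>0$. Starting from \eqref{V} and applying Lemma \ref{packet} $J$ times, we get
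$$
-\sum_{i=1}^J\PP\dv(b_i^2\,\eta_i\otimes\eta_i)\in\mathcal A
$$
for all real trigonometric polynomials $b_i$. Letting $b_i\to\rho_i^{1/2}$ in $C^\infty$ gives $\phi\in\mathcal A$. \epf

\section{Proof of Theorem \ref{th2}}\label{sec5}

Now let $d=2$ and $f\in H$. We write $|\cdot|$ and $(\cdot,\cdot)$ for the norm and the inner product of $H$. Recall that NS defines a continuous semigroup on $H$, and that solutions with data in $H^1$ belong to $L^2_{\rm loc}H^2$ (see \cite{CF}). Fix a trigonometric polynomial $\phi\in H$. Constants may depend on $\phi$ and $f$.

Let $n_1<n_2<\cdots$ be the integers that are sums of two squares. A theorem of Richards \cite{Ri} states that $\limsup_i(n_{i+1}-n_i)/\log n_i\ge1/4$. So there are arbitrarily large $\lambda$ such that
$$
\big||k|^2-\lambda\big|\ge g:=\tfrac1{10}\log\lambda\qquad\text{for all }k\in\Z^2 .
$$
Take such a $\lambda$, so large that $P_\lambda\phi=\phi$, where $P_\lambda$ is the projection onto the frequencies $|k|^2<\lambda$. Put
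$$
\Phi(u)=|\nabla u|^2-\lambda|u|^2,\qquad y=(-\Delta-\lambda)u .
$$
By \eqref{orth}, solutions satisfy
\begin{equation}\label{cone}
\frac d{dt}\Big[e^{2\lambda t}\Big(\Phi(u)-\frac{|f|^2}{4\lambda}\Big)\Big]=-2e^{2\lambda t}\Big|y-\frac f2\Big|^2 .
\end{equation}
Hence $\mathcal C_\lambda=\{u\in H\cap H^1:\Phi(u)\le|f|^2/(4\lambda)\}$ is forward invariant. It contains $P_\lambda H$.

\subsection{Existence of eternal solutions}

The next lemma is essentially due to \cite{CFKM}. We include the short proof.

\begin{lem}\label{eternal}
There is an eternal solution $u=u^\lambda$ with values in $\mathcal C_\lambda$ such that $P_\lambda u(0)=\phi$. It satisfies
\begin{equation}\label{back}
1+|u(t)|^2\lesssim e^{(2\lambda+1)|t|}\big(1+|u(0)|^2\big),\qquad t\le0 .
\end{equation}
\end{lem}
\pf In $\mathcal C_\lambda$ we have $g|u-P_\lambda u|^2\le\lambda|P_\lambda u|^2+C$. Along a solution in $\mathcal C_\lambda$,
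$$
\tfrac d{dt}|u|^2=-2|\nabla u|^2+2(f,u)\ge-(2\lambda+1)|u|^2-C,
$$
which gives \eqref{back}. These two bounds show that the homotopy $(t,u_0)\mapsto P_\lambda NS(u_0)(t)$ is proper on $[0,T]\times P_\lambda H$. At $t=0$ it is the identity. By degree theory it is onto $P_\lambda H$ at $t=T$.

We thus obtain a solution on $[-T,\infty)$ with values in $\mathcal C_\lambda$ and $P_\lambda u(0)=\phi$. On bounded time intervals it is bounded in $H^1$, uniformly in $T$. Let $T\to\infty$ and extract a subsequence that converges in $C_{\rm loc}(\R;H)$. \epf

\subsection{Convergence in the critical norm}

\begin{lem}\label{tail}{\rm(Smallness of the high frequencies)}
We have $\|u^\lambda(0)-\phi\|_{X^{-1}}\to0$ as $\lambda\to\infty$.
\end{lem}
\pf Let $u=u^\lambda$ and
$$
Z=\sum_{|k|^2>\lambda}(|k|^2-\lambda)|\widehat u(k,0)|^2 .
$$
Then $\Phi(u(0))\ge Z-\lambda|\phi|^2$, and $B:=1+|u(0)|^2\lesssim1+Z/g$. For $0<\tau\le1$, integration of \eqref{cone} over $[-\tau,0]$ gives
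\begin{equation}\label{budget}
Z+2\int_{-\tau}^0e^{2\lambda t}\Big|y-\frac f2\Big|^2dt\le\lambda|\phi|^2+C .
\end{equation}

We show that the low frequencies use up almost all of the right side. For $\psi=\phi$ or $\psi=\Delta\phi$, the equation gives $|\frac d{dt}(u,\psi)|\lesssim1+|u|^2$. So by \eqref{back},
$$
|(u(t)-u(0),\psi)|\lesssim\lambda^{-1}Be^{2\lambda|t|},\qquad-1\le t\le0 .
$$
Since $P_\lambda u(0)=\phi$, it follows that
$$
\Big(\frac f2-y,\phi\Big)=\frac12(f,\phi)+\lambda(u,\phi)+(u,\Delta\phi)\ge\lambda|\phi|^2-CBe^{2\lambda|t|}.
$$
Therefore
$$
\Big|y-\frac f2\Big|^2\ge2\lambda\Big(\frac f2-y,\phi\Big)-\lambda^2|\phi|^2\ge\lambda^2|\phi|^2-C\lambda Be^{2\lambda|t|}.
$$
Inserting this in \eqref{budget}, we find a constant $C_3$, independent of $\lambda$ and $\tau$, such that
$$
Z\le\lambda|\phi|^2e^{-2\lambda\tau}+C_3\big(1+\lambda\tau(1+Z/g)\big).
$$
Choose $\tau=g/(2C_3\lambda)$. Then $Z\le2\lambda|\phi|^2e^{-g/C_3}+2C_3+g$. Hence $Z\lesssim\lambda^{1-\gamma}$ for some $\gamma\in(0,1)$ independent of $\lambda$.

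By the divisor bound, the circle $|k|^2=n$ contains $O(n^{\gamma/2})$ lattice points. The Cauchy-Schwarz inequality now gives
$$
\|u(0)-\phi\|_{X^{-1}}^2\le Z\sum_{|k|^2>\lambda}\frac1{|k|^2(|k|^2-\lambda)}\lesssim\lambda^{1-\gamma}\,\lambda^{\gamma/2-1}\log\lambda\to0 .
$$
\epf

\noindent{\bf Proof of Theorem \ref{th2}.} By Lemma \ref{tail} and Proposition \ref{stab}(i), $u^\lambda\to NS(\phi)$ in $L^2(0,T;X^0)$ for some $T>0$. Along a subsequence, $u^\lambda(t)\to NS(\phi)(t)$ in $H$ for almost every $t\in(0,T)$. Each $u^\lambda(t)$ is the value at time zero of an eternal solution, namely $u^\lambda(t+\cdot)$. Letting $t\to0$, we see that $\phi$ lies in the closure of the set of such values. Trigonometric polynomials are dense in $H$, and the theorem follows. \epf

\appendix
\section{Stability of the Navier-Stokes equation in $X^{-1}$}

We record a variant of the estimates in \cite{LL}.

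\begin{prop}\label{stab}
Assume that $f=0$, or that $d=2$ and $f\in H$. Let $\phi$ be smooth and $\|\phi_n-\phi\|_{X^{-1}}\to0$, where all these fields are divergence free with zero mean.
\begin{itemize}
\item[\rm(i)] Mild solutions are unique in $L^2(0,T;X^0)$. For some $T>0$ and all large $n$, $NS(\phi_n)$ exists in this space, and it converges there to $NS(\phi)$.
\item[\rm(ii)] Let $f=0$. A mild solution in $L^2(0,T;X^0)$ is smooth on $(0,T]$. Moreover, $NS(\phi_n)(t)\to NS(\phi)(t)$ in $C^\infty$ for every $0<t<T(\phi)$.
\end{itemize}
\end{prop}
\pf We have $\||k|e^{-|k|^2t}\|_{L^2(0,\infty)}\le1$. So the inequalities of Minkowski and Young give
$$
\|e^{t\Delta}u_0\|_{L^2X^0}\le\|u_0\|_{X^{-1}},\qquad\|\mathscr B(u,v)\|_{L^2X^0}\lesssim\|u\|_{L^2X^0}\|v\|_{L^2X^0}.
$$
In two dimensions, the force term in \eqref{NSI} is bounded in $X^0$ by $\sum|k|^{-2}|\widehat f(k)|\lesssim\|f\|_2$. For small $T$ and large $n$, the first two terms of \eqref{NSI} are therefore small in $L^2(0,T;X^0)$. The contraction principle gives existence and continuous dependence. Uniqueness follows by splitting $(0,T)$ into intervals on which both solutions are small. This proves (i).

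For (ii), note that $u(t_0)\in X^0$ for almost every $t_0$. The bound $\|e^{t\Delta}\PP\dv F\|_{X^0}\lesssim t^{-1/2}\|F\|_{X^0}$ yields a local solution with datum $u(t_0)$. It is smooth for $t>t_0$, and at such times it depends continuously in $C^\infty$ on the datum in $X^0$. By (i), it coincides with $u$. It cannot lose smoothness on $(t_0,T]$, since $\frac d{dt}\|u\|_{H^m}^2\lesssim\|u\|_\infty^2\|u\|_{H^m}^2$ for every $m$.

Finally, by (i), each subsequence of $NS(\phi_n)$ has a further subsequence that converges in $X^0$ at almost every small time. The smoothing just described and continuous dependence in $H^m$ give the last assertion. \epf

\end{document}
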